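\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Critical exponent for the spontaneous magnetization of long range Ising and $\phi^4$ models below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\jh}{\hat\jmath}
\newcommand{\erem}{\hfill$\diamond$}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcounter{parag}[section]
\renewcommand{\theparag}{\thesection.\arabic{parag}}
\newcommand{\para}[1]{\medskip\refstepcounter{parag}\noindent\textbf{\theparag\ #1}}

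\begin{document}
\maketitle

\begin{abstract}
We consider spread-out Ising models and weakly coupled $\phi^4$ models on $\mb Z^d$, $d=1,2,3$, with ferromagnetic interactions decaying like $|x|^{-d-\alpha}$. We take $\eps=2\alpha-d$ small and positive, so that $d$ is below the upper critical dimension. We prove that the spontaneous magnetization vanishes at the critical point with the non mean field exponent $\frac12-\frac{\eps}{3\alpha}+O(\eps^2)$, and that the susceptibility diverges with exponent $1+\frac{\eps}{3\alpha}+O(\eps^2)$ from both sides. This confirms, in the ordered phase, the $\eps$ expansion predicted in 1972. The proof uses a flow in the range of the interaction, which is closed by the signs of the Ursell functions, and a comparison inequality derived from the Lee--Yang theorem.
\end{abstract}

\section{Introduction}

This paper concerns the onset of order at a non-Gaussian critical point. Let $d\in\{1,2,3\}$ and $\Lambda=\mb Z^d/N\mb Z^d$. For $\beta,h>0$, the magnetization is
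\begin{align}\label{model}
m(\beta,h)=\lim_{N\to\infty}\tfrac1{|\Lambda|}\,\partial_h\log\int e^{\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x}\prod_{x\in\Lambda}P(\mathrm d\sigma_x).
\end{align}
Here $P$ is an Ising or $\phi^4$ single spin distribution, and $J\geq0$ decays like $|x|^{-d-\alpha}$. Kernels on $\mb Z^d$ are periodized when they are used on $\Lambda$. The spontaneous magnetization, the susceptibility and the critical point are
\begin{align*}
m^*(\beta)=\lim_{h\searrow0}m(\beta,h),\qquad \chi(\beta)=\lim_{h\searrow0}\frac{m(\beta,h)-m^*(\beta)}h,\qquad\beta_c=\inf\{\beta:m^*(\beta)>0\}.
\end{align*}

The bound $m^*(\beta_c+t)\geq c\,t^{1/2}$ holds in great generality \cite{ABF}. For $\alpha<2$ the upper critical dimension is $2\alpha$, and above it the mean field exponents are known to be exact for reflection positive interactions \cite{AF}. At the upper critical dimension one expects logarithmic corrections. For the weakly coupled short range $\phi^4_4$ model, these were established for the susceptibility in \cite{HT,BBS}, and for the magnetization at the critical temperature by Lohmann \cite{Loh}, on the basis of \cite{GK}.

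Below the upper critical dimension the exponents themselves should change. Put $\eps=2\alpha-d>0$. Following Wilson and Fisher \cite{WF}, Fisher, Ma and Nickel \cite{FMN} expanded the exponents in powers of $\eps$. Their calculation, combined with the scaling relations, predicts
\begin{align}\label{pred}
m^*(\beta_c+t)\approx t^{\frac12-\frac\eps{3\alpha}+O(\eps^2)},\qquad\chi(\beta_c\pm t)\approx t^{-1-\frac\eps{3\alpha}+O(\eps^2)}.
\end{align}
Statements of this kind are classical for hierarchical models \cite{BS}. For translation invariant $\phi^4$ models, a non-Gaussian fixed point was constructed in \cite{BMS}, Slade \cite{Sla} proved the prediction for the susceptibility in the high temperature phase, and Lohmann, Slade and Wallace \cite{LSW} determined the decay of the critical two-point function. These three works stay in the symmetric phase. The authors of \cite{BBS} point out that their method, on which \cite{Sla,LSW} are based, does not reach the low temperature phase. Lohmann \cite{Loh} notes that its large field bounds are also too weak for his treatment of the magnetization. To our knowledge, no value other than $\frac12$ has been established for the exponent of $m^*$ in a translation invariant three dimensional ferromagnet.

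We will prove (\ref{pred}). The interaction is taken to be a superposition of scales,
\begin{align}\label{defJ}
J(x)=\alpha\int_0^\infty e^{-\alpha\ell}\,p_{Le^\ell}(x)\ud\ell,\qquad L\geq1.
\end{align}
We fix a constant $K\geq200$ and make two assumptions.
\begin{itemize}
\item[(A1)] The $p_R$, $R\geq1$, are even probability distributions on $\mb Z^d$, continuous in $R$, with
\begin{align*}
p_R(x)\leq KR^{-d}e^{-|x|/(KR)},\qquad0\leq\hat p_R(k)\leq K\prod_{i=1}^d(1+R|k_i|)^{-2}\quad\text{for }k\in[-\pi,\pi]^d.
\end{align*}
\item[(A2)] $P$ is uniform on $\{\pm1\}$, or proportional to $e^{-\lambda\sigma^4-\nu\sigma^2}\ud\sigma$ with $\lambda>0$. Its cumulants satisfy $\mf c_2=1$, $|\mf c_6|\leq K\mf c_4^2$ and $|\mf c_8|\leq K|\mf c_4|^3$.
\end{itemize}
For example, $p_R(x)\propto e^{-|x|_1/R}$ satisfies (A1) for suitable $K$, and gives $J(x)\asymp L^{-d}(1+|x|/L)^{-d-\alpha}$. The bare coupling constant is
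\begin{align*}
g_0=|\mf c_4|\,L^{-d}>0 .
\end{align*}
For Ising spins, $(\mf c_4,\mf c_6,\mf c_8)=(-2,16,-272)$, and $g_0$ is small when $L$ is large. For $\phi^4$ spins with small $\lambda$, we have $\mf c_4\sim-24\lambda$, $\mf c_6=O(\lambda^2)$ and $\mf c_8=O(\lambda^3)$, and $g_0$ is small even if $L=1$.

\begin{thm}\label{main}
There are $\eps_0,\bar g,C>0$, depending only on $d$ and $K$, with the following property. Assume (A1), (A2), $0<\eps=2\alpha-d\leq\eps_0$ and $g_0\leq\bar g$. Put
\begin{align*}
\hat\beta=\frac12-\frac\eps{3\alpha},\qquad\hat\gamma=1+\frac\eps{3\alpha}.
\end{align*}
Then there are $c',C'>0$ such that, for all small $t>0$,
\begin{align}
c'\,t^{\hat\beta+C\eps^2}&\leq m^*(\beta_c+t)\leq C'\,t^{\hat\beta-C\eps^2},\label{mainm}\\
c'\,t^{-\hat\gamma+C\eps^2}&\leq\ \chi(\beta_c\pm t)\ \leq C'\,t^{-\hat\gamma-C\eps^2}.\label{mainchi}
\end{align}
\end{thm}

In $d=3$, the exponent in (\ref{mainm}) is $\frac12-\frac29\eps+O(\eps^2)$. The new statements are (\ref{mainm}) and the case $\beta_c+t$ of (\ref{mainchi}). The case $\beta_c-t$ is the analogue of the one component result of \cite{Sla}. Here it also covers Ising spins, and $g_0$ does not have to be close to its fixed point value.

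\begin{rem}
As in \cite{Sla}, the upper and lower bounds differ by $O(\eps^2)$ in the exponent. We do not prove that the exponents exist as limits, or that the two exponents of $\chi$ agree beyond first order. The method needs a one component ferromagnet with a long range tail, and says nothing about nearest neighbor models.\erem
\end{rem}

\begin{rem}
Several ingredients come from earlier work. Our flow equation is that of Polchinski \cite{Pol,BK}. Hutchcroft \cite{Hut} uses differential equations in the range of the interaction for long range percolation. We close the hierarchy by alternating bounds, in the spirit of the skeleton inequalities \cite{BFS}, with signs supplied by Shlosman \cite{Shl} and by Camia, Jiang and Newman \cite{CJN}. Lee--Yang inequalities for cumulants are due to Newman \cite{New}, and were used to control a hierarchical flow in \cite{HHW}. The plan of stopping a symmetric flow at a suitable scale, and treating all larger scales in one step, is that of \cite{Loh}. Here that step is Proposition \ref{compare}, and it needs no expansion.\erem
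\end{rem}

\noindent
Section \ref{sinput} lists the known results that we use, and section \ref{sheur} explains where the exponents come from. The flow is set up in section \ref{sflow} and estimated in section \ref{sbounds}. Theorem \ref{main} is proven in section \ref{sproof}. The appendix derives some consequences of the Lee--Yang theorem.

\begin{rem}\textbf{Smallness conditions.} We set $\eta=1/(2K)\leq1/400$. A threshold $g_1>0$ is chosen small, depending on $d$ and $K$. Then $\eps_0$ and $\bar g$ are chosen small, depending on $g_1$. In particular, $\frac12\leq\alpha\leq1.6$ and $(d-\alpha)/\alpha\geq\frac78$.\\[3pt]
\textbf{Notation.} The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d$ and $K$. Primed constants $c',C'$ may also depend on $\eps$, $L$ and $P$. None of them depends on $N$, $\beta$ or the scale. We write $\int_k=|\Lambda|^{-1}\sum_k$ for the average over the dual torus, regarded as a subset of $(-\pi,\pi]^d$.\erem
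\end{rem}

\section{The correlation inequalities}\label{sinput}

\begin{thm}\label{known}
Consider finitely many Ising or $\phi^4$ spins with nonnegative pair couplings, diagonal couplings included, in a constant field $h$.
\begin{enumerate}
\item \emph{(\cite{Gri,GHS})} For $h\geq0$, $\la\sigma_x\ra$ is nondecreasing in each coupling, and the third cumulants satisfy $\la\sigma_x;\sigma_y;\sigma_z\ra\leq0$.
\item \emph{(\cite{LY,New})} The partition function is a constant times $\prod_i(1+h^2/t_i^2)$, where $t_i>0$ and $\sum_it_i^{-2}<\infty$.
\item \emph{(\cite{Shl,CJN})} Let $u_n(x_1,\dots,x_n)$ be the joint cumulant of $\sigma_{x_1},\dots,\sigma_{x_n}$ at $h=0$, where points may coincide. For even $n$, $(-1)^{n/2-1}u_n$ is nonnegative and is nondecreasing in each coupling.
\end{enumerate}
\end{thm}

These statements pass from Ising to $\phi^4$ spins by the approximation of Simon and Griffiths \cite{SG}. We also use the standard fact that the limit (\ref{model}) exists and is analytic in $h>0$. This follows from convergence of the pressure \cite{LP} and item 2. The limit is concave and strictly increasing in $h$.

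For a system as in Theorem \ref{known}, write the magnetization per site as
\begin{align}\label{taylor}
M(h)=a_2h-\tfrac16a_4h^3+\tfrac1{120}a_6h^5-\cdots.
\end{align}
For $\varphi>0$, let $Q(\varphi)$ be the square of the largest solution $m\geq0$ of $m=M(\varphi m)$. This is the squared magnetization produced by an additional Curie--Weiss coupling of strength $\varphi$. The following lemma is proven in the appendix.

\begin{lem}\label{LY}
\begin{enumerate}
\item[(a)] $h/M(h)$ increases strictly from $1/a_2$ to $\infty$. Thus $Q$ is continuous and nondecreasing, vanishes exactly for $\varphi\leq1/a_2$, and satisfies $Q(h/M(h))=M(h)^2$. Moreover, $\varphi^2Q(\varphi)$ is convex.
\item[(b)] $h/M(h)\leq1/a_2+a_4h^2/(6a_2^2)$. Hence $\varphi^2Q(\varphi)\geq6a_2^2(\varphi-1/a_2)/a_4$.
\item[(c)] If $0\leq1-1/(a_2\varphi)\leq\zeta\leq5a_4^2/(3a_2a_6)$, then $\varphi^2Q(\varphi)\leq12\zeta a_2/a_4$.
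\item[(d)] For $h>0$, we have $M-hM'>0$ and $h^2|M''|\leq3(M-hM')$.
\item[(e)] For $h>0$, we have $h|M''|\leq CM'\,\big(M/(hM')\big)^{1/8}$.
\end{enumerate}
\end{lem}

\section{Heuristic derivation of the exponents}\label{sheur}

Keep only the scales up to $R=Le^\ell$ in (\ref{defJ}). The discarded couplings have total strength $T=e^{-\alpha\ell}$, and act roughly as a Curie--Weiss interaction. If $a_2,a_4$ refer to the truncated model and $\Gamma=a_4/a_2^4$, the equation of state of the full model should therefore be
\begin{align}\label{landau}
h\approx(a_2^{-1}-T)\,M+\tfrac16\Gamma M^3 .
\end{align}
This neglects fluctuations on scales above $R$, whose variance is of order $b=R^{-d}/T$. Suppose that $Ta_2=1+\eta$. Then (\ref{landau}) at $h=0$ gives $M^2\asymp T/\Gamma=b/g$, where
\begin{align*}
g=\Gamma\,T^{-2}R^{-d}=\Gamma L^{-d}e^{\eps\ell}.
\end{align*}
So the neglected fluctuations are small compared to $M$ if $g$ is small.

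To relate $\ell$ to the temperature, let $Z=-\beta\partial_\beta a_2^{-1}$. A one loop calculation gives
\begin{align*}
\partial_\ell\log\Gamma\approx-3\omega,\qquad\partial_\ell\log Z\approx-\omega,\qquad\omega\asymp g.
\end{align*}
Hence $\partial_\ell\log g\approx\eps-3\omega$. So $g$ settles at order $\eps$, the average of $\omega$ is about $\eps/3$, and $Z\approx e^{-\eps\ell/3}$. The shape of $p_R$ affects $\omega/g$, but not the factor $3$.

At $\beta=\beta_c+t$, the product $Ta_2$ reaches $1+\eta$ when $tZ\approx T$, that is, when $t\approx e^{-(\alpha-\eps/3)\ell}$. At this scale $m^*\approx e^{-(d-\alpha)\ell/2}$ and $\chi\approx e^{\alpha\ell}$. This gives (\ref{pred}), because
\begin{align}\label{exponents}
\frac{d-\alpha}{2(\alpha-\eps/3)}=\hat\beta+O(\eps^2),\qquad\frac{\alpha}{\alpha-\eps/3}=\hat\gamma+O(\eps^2).
\end{align}
The truncated model is still disordered at the scale where we stop, even though the full model is ordered. This is why the flow only has to be computed at $h=0$.

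\section{The flow in the range of the interaction}\label{sflow}

From now on we use $\sqrt\beta\,\sigma_x$ as the spin variable, and call it $\sigma_x$ again. The coupling is then $J$, and $\beta$ appears only in the single spin distribution. Define
\begin{align*}
R=Le^\ell,\qquad T=e^{-\alpha\ell},\qquad b=R^{-d}/T,\qquad j=j_\ell=\alpha T\,p_R .
\end{align*}
The \emph{model at scale} $\ell\in[0,\infty]$ is the model on $\Lambda$ with coupling $\int_0^\ell j_s\ud s$. We write $M_\ell$ and $Q_\ell$ for its functions $M$ and $Q$, and a dot for $\partial_\ell$. Note that $\dot T=-\jh(0)$. By (A1),
\begin{align}\label{kernel}
1-\hat p_R(k)\leq CR^2|k|^2,\qquad\int_k\hat p_R(k)\,(1+R|k|)^{1/2}\leq C(R^{-d}+N^{-d}).
\end{align}
In particular, $\Vert j\Vert_\infty\leq CT(R^{-d}+N^{-d})$.

\para{The flow in a magnetic field.} The next proposition is the rigorous version of (\ref{landau}). The first inequality in (\ref{sandwich}) is a mean field bound of a classical type \cite{Tho}. The second shows that this bound errs by at most $O(b)$.

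\begin{prop}\label{compare}
Let $h>0$, $m=M_\infty(h)$ and $\kappa=h/m$. Then, for every $\ell$,
\begin{align}\label{sandwich}
m^2\leq Q_\ell(T+\kappa)\leq m^2+Cb+CN^{-d}/\kappa .
\end{align}
Moreover, let $h_\ell$ be the inverse function of $M_\ell$, and put $f_\ell(\mu)=h_\ell(\mu)-T\mu$. Then
\begin{align}\label{fflow}
0\leq\dot f_\ell(\mu)\leq\tfrac12\Vert j\Vert_\infty\,\frac{|M_\ell''|}{M_\ell'}\big(h_\ell(\mu)\big).
\end{align}
\end{prop}

\begin{proof}
At fixed field, $\dot M_\ell=\frac12\sum_{x,y}j(x-y)\la\sigma_0;\sigma_x\sigma_y\ra$. By translation invariance, this equals
\begin{align}\label{Mdot}
\dot M_\ell=\jh(0)M_\ell M_\ell'-D,\qquad D=-\tfrac12\sum_{x,y}j(x-y)\la\sigma_0;\sigma_x;\sigma_y\ra .
\end{align}
All third cumulants are nonpositive, and their sum is $M_\ell''$. Hence $0\leq D\leq\frac12\Vert j\Vert_\infty|M_\ell''|$. Since $\dot h_\ell=-\dot M_\ell/M_\ell'$, we get $\dot f_\ell=D/M_\ell'$, which proves (\ref{fflow}).

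Now fix $\kappa$, and put $\varphi=T+\kappa$ and $m_\ell=Q_\ell(\varphi)^{1/2}$. This is continuous in $\ell\in[0,\infty]$, and $m_\infty=m$. Where $m_\ell>0$, we differentiate $m_\ell=M_\ell(\varphi m_\ell)$, which is allowed by Lemma \ref{LY}(d). The first term in (\ref{Mdot}) cancels the contribution of $\dot\varphi$, leaving
\begin{align*}
(1-\varphi M_\ell')\,\dot m_\ell=-D .
\end{align*}
At the field $\varphi m_\ell$, Lemma \ref{LY}(d) reads $\varphi^2m_\ell|M_\ell''|\leq3(1-\varphi M_\ell')$. Therefore
\begin{align*}
0\leq-\partial_\ell\,m_\ell^2\leq\frac{3\Vert j\Vert_\infty}{(T+\kappa)^2}\leq Cb+\frac{CN^{-d}\,T}{(T+\kappa)^2}.
\end{align*}
In particular $m_\ell$ stays positive as $\ell$ decreases from $\infty$. Integrating from $\ell$ to $\infty$, and using $b=L^{-d}e^{-(d-\alpha)\ell}$, gives (\ref{sandwich}).
\end{proof}

\para{The flow of the cumulants.} Let $u_n$ be the cumulants at scale $\ell$ and $h=0$. For even $n$, define
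\begin{align*}
U_n(k)&=\sum_{x_2,\dots,x_n}\cos(k\cdot x_2)\,|u_n(0,x_2,\dots,x_n)|,\\
E_n(k)&=\tfrac12\sum_{x_2,\dots,x_n}\cos(k\cdot x_2)\sum_{x,y}j(x-y)\,|u_{n+2}(0,x_2,\dots,x_n,x,y)|.
\end{align*}
Put $V_n=\beta\partial_\beta U_n$, $F_n=\beta\partial_\beta E_n$, $a_n=U_n(0)$ and $v_n=V_n(0)$. The $a_n$ are the coefficients in (\ref{taylor}).

Our $u_n$ is $\beta^{n/2}$ times a cumulant of the original spins, whose couplings are proportional to $\beta$. So Theorem \ref{known} gives $\beta\partial_\beta|u_n|\geq\frac n2|u_n|$. Hence $U_n,V_n,E_n,F_n$ are all cosine transforms of nonnegative functions, and each is bounded in absolute value by its value at $k=0$. Writing $\delta X=X(0)-X(k)$, we have
\begin{align}\label{loop}
\begin{aligned}
0&\leq E_n(0)\leq\Vert j\Vert_\infty a_{n+2},&\qquad0&\leq\delta E_n\leq\Vert j\Vert_\infty\,\delta U_{n+2},\\
0&\leq F_n(0)\leq\Vert j\Vert_\infty v_{n+2},&0&\leq\delta F_n\leq\Vert j\Vert_\infty\,\delta V_{n+2}.
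\end{aligned}
\end{align}
By symmetry and translation invariance of the cumulants,
\begin{align}\label{trace}
E_n(0)=\tfrac12\int_k\jh\,U_{n+2},\qquad F_n(0)=\tfrac12\int_k\jh\,V_{n+2}.
\end{align}

Let $W$ be the logarithm of the partition function in an inhomogeneous field. It satisfies $\dot W=\frac12\sum_{x,y}j(x-y)(\partial_x\partial_yW+\partial_xW\,\partial_yW)$, where $\partial_x$ differentiates in the field at $x$. We differentiate $n$ times at zero field and insert the signs from Theorem \ref{known}. This gives
\begin{align}\label{an}
\dot a_n=\tfrac12\,\jh(0)\sum_{i\text{ odd}}\binom ni a_{i+1}a_{n-i+1}-E_n(0).
\end{align}
Put $r_k=\jh(k)U_2(k)$ and $r=r_0$. Since $U_2(k)$ is a variance, $0\leq r_k\leq r$. Keeping the momentum $k$, the same calculation gives
\begin{align}\label{system}
\begin{aligned}
\dot U_2&=r_kU_2-E_2,\\
\dot U_4&=(2r_k+2r)U_4-E_4,\\
\dot U_6&=(2r_k+4r)U_6+4\jh(0)a_4U_4+6\jh(k)U_4^2-E_6,\\
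\dot V_2&=2r_kV_2-F_2,\\
\dot V_4&=(2r_k+2r)V_4+2\big(\jh(k)V_2+\jh(0)v_2\big)U_4-F_4 .
\end{aligned}
\end{align}
In the third line, $4$ of the $10$ ways to split six points into two triples keep $x_1$ and $x_2$ together, and $6$ separate them. The last two lines are the $\beta\partial_\beta$ derivatives of the first two. At $\ell=0$ the spins are independent, so
\begin{align}\label{initial}
U_n(k)=\beta^{n/2}|\mf c_n|,\qquad V_n=\tfrac n2U_n\qquad\text{at }\ell=0.
\end{align}

\section{Bounds on the flow}\label{sbounds}

As in section \ref{sheur}, we set
\begin{align*}
y=Ta_2,\qquad\Gamma=a_4/a_2^4,\qquad g=\Gamma\,T^{-2}R^{-d},\qquad Z=v_2/a_2^2 .
\end{align*}
Then $r=\alpha y$, $y(0)=\beta$ and $g(0)=g_0/\beta^2$. This section is devoted to the following result.

\begin{prop}\label{flow}
Suppose that $Le^{\bar\ell}\leq N$, and that $|y-1|\leq\eta$ on $[0,\bar\ell]$. Then, on $[0,\bar\ell]$,
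\begin{gather}
c'\leq g\leq g_1,\qquad\dot y=\alpha y(y-1)+O(g),\label{gy}\\
c'e^{-(\eps/3+C\eps^2)\ell}\leq Z\leq C'e^{-(\eps/3-C\eps^2)\ell}.\label{Z}
\end{gather}
\end{prop}

We work on the largest initial subinterval of $[0,\bar\ell]$ on which $g\leq g_1$, and show at the end that it is the whole interval. On it, $0.49\leq r\leq1.61$. We normalize by
\begin{align*}
\mf n_n=a_2\,(a_4/a_2)^{n/2-1},\qquad\tilde U_n=\frac{U_n}{\mf n_n},\qquad\tilde V_n=\frac{a_2}{v_2}\,\frac{V_n}{\mf n_n},\qquad\psi=\tilde U_2\in[0,1],
\end{align*}
and write $\tilde a_n=\tilde U_n(0)$ and $\tilde v_n=\tilde V_n(0)$. Thus $\tilde a_2=\tilde a_4=\tilde v_2=1$ and $r_k=r\hat p_R\psi$. The terms $E_n$ and $F_n$ are small because
\begin{align}\label{small}
\Vert j\Vert_\infty\,\mf n_{n+2}/\mf n_n\leq CTR^{-d}\,\Gamma a_2^3\leq Cg .
\end{align}

\para{Bounds at zero momentum.}

\begin{lem}\label{zero}
We have $\tilde a_6,\tilde v_4\leq K$ and $\tilde a_8,\tilde v_6\leq C$.
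\end{lem}

\begin{proof}
By (\ref{loop}), (\ref{system}) and (\ref{small}),
\begin{align}\label{rates}
\dot a_2/a_2=r+O(g),\qquad\dot a_4/a_4=4r+O(g\tilde a_6),\qquad\dot v_2/v_2=2r+O(g\tilde v_4).
\end{align}
For an upper bound on $\dot a_n$ or $\dot v_n$, we may drop the term $-E_n(0)$ from (\ref{an}), or the term $-F_n(0)$ from its $\beta\partial_\beta$ derivative. With $\Theta=Cg(1+\tilde a_6+\tilde v_4)$, we obtain the closed system
\begin{align*}
\partial_\ell\tilde a_6&\leq(\Theta-r)\tilde a_6+10r,&\partial_\ell\tilde a_8&\leq(\Theta-2r)\tilde a_8+56r\tilde a_6,\\
\partial_\ell\tilde v_4&\leq(\Theta-r)\tilde v_4+4r,&\partial_\ell\tilde v_6&\leq(\Theta-2r)\tilde v_6+6r\tilde a_6+20r\tilde v_4 .
\end{align*}
By (\ref{initial}) and (A2), initially $\tilde a_6,\tilde a_8\leq K$, $\tilde v_4=2$ and $\tilde v_6\leq3K$. While $\tilde a_6,\tilde v_4\leq K$, we have $\Theta\leq r/2$ if $g_1$ is small. The derivative of $\tilde a_6$ or $\tilde v_4$ is then negative whenever that quantity equals $K$, so neither can exceed $K$. The other two inequalities now bound $\tilde a_8$ and $\tilde v_6$.
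\end{proof}

All errors in (\ref{rates}) are therefore $O(g)$. This proves the equation for $\dot y$ in (\ref{gy}). It also gives $\dot g/g=\eps+O(g)$. Consequently,
\begin{align}\label{slow}
g\geq\min\{g(0),\eps/C\},\qquad g(s)\leq g(\ell)\,e^{(\ell-s)/10}\quad\text{for }s\leq\ell .
\end{align}

\para{Bounds at small momentum.} Let $z=R^2|k|^2$, so that $\dot z=2z$ at fixed $k$.

\begin{lem}\label{local}
Each $X\in\{\psi,\tilde U_4,\tilde V_2,\tilde U_6,\tilde V_4\}$ satisfies $0\leq\delta X\leq C\min\{1,z\}$.
\end{lem}

\begin{proof}
The bound by a constant follows from Lemma \ref{zero}. For the bound by $Cz$, we apply $\delta$ to (\ref{system}) and drop the nonpositive terms $-\delta E_n$ and $-\delta F_n$. Since $1-\hat p_R\psi^2\leq(1-\hat p_R)+2\,\delta\psi$, the first equation gives
\begin{align*}
\partial_\ell\,\delta U_2\leq2r\,\delta U_2+Cza_2,\qquad\text{hence}\qquad\partial_\ell\,\delta\psi\leq(r+Cg)\,\delta\psi+Cz .
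\end{align*}
We have $\delta\psi=0$ initially, and $r+Cg\leq1.7<2$. So $\delta\psi\leq Cz$, and therefore $r-r_k\leq Cz$.

Next, $4ra_4-(2r_k+2r)U_4=(2r_k+2r)\,\delta U_4+2(r-r_k)a_4\leq4r\,\delta U_4+Cza_4$. The linear term for $V_2$ is treated in the same way. By (\ref{rates}),
\begin{align*}
\partial_\ell\,\delta X\leq Cg\,\delta X+Cz\qquad\text{for }X=\tilde U_4,\tilde V_2,
\end{align*}
so these two also satisfy $\delta X\leq Cz$.

For $U_6$ and $V_4$, the linear terms have rates at most $6r$ and $4r$, while the normalizations grow at rates $7r+O(g)$ and $5r+O(g)$. After normalization, the remaining product terms in (\ref{system}) are $r$ times polynomials in $\hat p_R$, $\tilde U_4$ and $\tilde V_2$. They differ by $O(z)$ from their values at $k=0$. Thus $\partial_\ell\,\delta X\leq(Cg-r)\,\delta X+Cz$ for $X=\tilde U_6,\tilde V_4$, and the lemma follows.
\end{proof}

\para{Comparison with tree diagrams.}

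\begin{lem}\label{tree}
Each of the four differences
\begin{align*}
\tilde U_4-\psi^2,\qquad\tilde V_2-\psi^2,\qquad\tilde U_6-(4\psi^2+6\psi^3),\qquad\tilde V_4-(2\psi^2+2\psi^3)
\end{align*}
is bounded in absolute value by $C(g+e^{-\ell/4})(1+R|k|)^{1/2}$.
\end{lem}

\begin{proof}
The first line of (\ref{system}) gives
\begin{align*}
\dot\psi=(r_k-r)\psi+\big(\delta E_2-E_2(0)\,\delta\psi\big)/a_2 .
\end{align*}
By (\ref{loop}), (\ref{small}) and Lemma \ref{local}, the last term is $O(g\min\{1,z\})$. In the same way,
\begin{align*}
\dot X=2(r_k-r)X+O(g\min\{1,z\})\qquad\text{for }X=\tilde U_4,\ \tilde V_2,\ \psi^2 .
\end{align*}
All three equal $1$ at $\ell=0$, and $r_k-r\leq0$. We use $\min\{1,z\}\leq z^{1/4}$ and (\ref{slow}) to get
\begin{align}\label{tree1}
|\tilde U_4-\psi^2|+|\tilde V_2-\psi^2|\leq C\int_0^\ell g(s)\,(Le^s|k|)^{1/2}\ud s\leq Cg\,(R|k|)^{1/2}.
\end{align}

The third and fifth lines of (\ref{system}), together with Lemma \ref{zero}, give
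\begin{align*}
\partial_\ell\tilde U_6&=(2r_k-3r)\tilde U_6+4r\tilde U_4+6r\hat p_R\tilde U_4^2+O(g),\\
\partial_\ell\tilde V_4&=(2r_k-3r)\tilde V_4+2r\tilde U_4+2r\hat p_R\tilde V_2\tilde U_4+O(g).
\end{align*}
On the other hand, $\dot\psi=(r_k-r)\psi+O(g)$ and $r_k=r\hat p_R\psi$ imply
\begin{align*}
\partial_\ell\psi^2=(2r_k-3r)\psi^2+r\psi^2+O(g),\qquad\partial_\ell\psi^3=(2r_k-3r)\psi^3+r\hat p_R\psi^4+O(g).
\end{align*}
Let $X$ be either of the last two differences in the lemma. Subtracting, and using (\ref{tree1}), we find
\begin{align*}
\dot X=(2r_k-3r)X+O\big(g\,(1+R|k|)^{1/2}\big).
\end{align*}
Here $2r_k-3r\leq-0.49$, and $|X|\leq C$ at $\ell=0$. Integrating with the help of (\ref{slow}) completes the proof.
\end{proof}

\para{Proof of Proposition \ref{flow}.} By (\ref{trace}) and (\ref{system}), we have the identities
\begin{align*}
\frac{\dot\Gamma}\Gamma=\frac{a_4}{a_2}\int_k\jh\,\big(2\tilde U_4-\tfrac12\tilde U_6\big),\qquad\frac{\dot Z}Z=\frac{a_4}{a_2}\int_k\jh\,\big(\tilde U_4-\tfrac12\tilde V_4\big).
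\end{align*}
Note that $(a_4/a_2)\,\jh=\alpha y^3gR^d\hat p_R$. When we insert Lemma \ref{tree}, the terms in $\psi^2$ cancel. By (\ref{kernel}),
\begin{align}\label{oneloop}
\frac{\dot\Gamma}\Gamma=-3\omega+O\big(g^2+ge^{-\ell/4}\big),\qquad\frac{\dot Z}Z=-\omega+O\big(g^2+ge^{-\ell/4}\big),
\end{align}
where $\omega=\alpha y^3gR^d\int_k\hat p_R\psi^3$. The integrand is nonnegative. By (\ref{kernel}) and Lemma \ref{local}, it is at least $\frac12$ for $|k|\leq c/R$. Hence $\omega\geq cg$, and for small $g_1$,
\begin{align*}
\dot g\leq g\,\big(\eps-cg+Cg_1e^{-\ell/4}\big).
\end{align*}
The function $G=g\exp(-Cg_1\int_0^\ell e^{-s/4}\ud s)$ lies between $g/2$ and $g$, and satisfies $\dot G\leq G(\eps-cG)$. Comparison with the logistic equation gives
\begin{align}\label{gupper}
g\leq2\max\{g(0),\eps/c\},\qquad g\leq C(\eps+1/\ell).
\end{align}
The first bound is less than $g_1$ if $\eps_0$ and $\bar g$ are small. So our subinterval is all of $[0,\bar\ell]$. Together with (\ref{slow}), this proves (\ref{gy}).

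By (\ref{gupper}), $\int_0^\ell(g^2+ge^{-s/4})\ud s\leq C\eps^2\ell+C$. Eliminating $\omega$ from (\ref{oneloop}), we obtain
\begin{align*}
\Big|\log\frac{Z(\ell)}{Z(0)}-\frac13\log\frac{\Gamma(\ell)}{\Gamma(0)}\Big|\leq C\eps^2\ell+C .
\end{align*}
Finally, $Z(0)=1/\beta$ and $\Gamma(\ell)/\Gamma(0)=e^{-\eps\ell}g(\ell)/g(0)$. Since $c'\leq g\leq g_1$, (\ref{Z}) follows.\qed

\section{Proof of the main theorem}\label{sproof}

\para{The critical window.} Let $\ell_N=\log(N/L)$. At fixed $\ell$, $y$ increases from $0$ to $\infty$ as a function of $\beta$, because $v_2\geq a_2$. So $I_\ell=\{\beta:|y-1|\leq\eta\}$ is a compact interval whose endpoints are $C^1$ in $\ell$. Whenever Proposition \ref{flow} applies, and $g_1$ is small,
\begin{align}\label{repel}
\dot y\text{ is nonzero and has the sign of }y-1\quad\text{if}\quad\eta/2\leq|y-1|\leq\eta .
\end{align}
It follows that the intervals $I_\ell$ decrease for $\ell\in[0,\ell_N]$. Indeed, if they decrease up to $\bar\ell<\ell_N$, then Proposition \ref{flow} applies to every $\beta\in I_{\bar\ell}$. By (\ref{repel}), both endpoints move inward at $\bar\ell$ with nonzero speed, so the intervals continue to decrease beyond $\bar\ell$.

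Let $\beta_N\in I_{\ell_N}$ be the point where $y(\ell_N)=1$. By (\ref{repel}), at $\beta_N$ we have $|y-1|\leq\eta/2$ on all of $[0,\ell_N]$. In particular, $|\beta_N-1|\leq\eta/2$. We pass to a subsequence of $N$ along which $\beta_N$ converges to some $\beta_\infty$.

\para{The stopping scale.} Fix $\beta\in I_0$ with $t=|\beta-\beta_\infty|>0$. Let $\ell_*$ be the largest $\ell\leq\ell_N$ for which $\beta\in I_\ell$. A subscript $*$ will denote values at $\ell_*$. By the definition of $Z$,
\begin{align}\label{width}
\frac1{y(\ell_*,\beta_N)}-\frac1{y(\ell_*,\beta)}=e^{\alpha\ell_*}\int_{\beta_N}^\beta Z(\ell_*,\beta')\,\frac{\mathrm d\beta'}{\beta'} .
\end{align}
The left side is bounded, and (\ref{Z}) holds throughout the integral. Hence $\ell_*$ stays bounded as $N\to\infty$.

So for large $N$, $\beta$ is an endpoint of $I_{\ell_*}$. We have $y_*=1+\eta$ if $\beta>\beta_\infty$, and $y_*=1-\eta$ if $\beta<\beta_\infty$. The left side of (\ref{width}) then has absolute value between $\eta/4$ and $2\eta$. We pass to a further subsequence along which $\ell_*$ and $g_*$ converge, and use the same symbols for the limits. From (\ref{Z}) and (\ref{width}),
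\begin{align}\label{tl}
c'e^{-(\alpha-\eps/3+C\eps^2)\ell_*}\leq t\leq C'e^{-(\alpha-\eps/3-C\eps^2)\ell_*}.
\end{align}
We write $\bar M(h)=\lim_{N\to\infty}M_\infty(h)=\sqrt\beta\,m(\beta,\sqrt\beta\,h)$. Then $M^*:=\bar M(0+)=\sqrt\beta\,m^*(\beta)$ and $\bar M'(0+)=\beta\chi(\beta)$.

\para{The disordered phase.} Let $\beta<\beta_\infty$. At scale $\ell_*$ we have $(1+\eta)T_*\leq1/a_2\leq2T_*$. The left side of (\ref{sandwich}) is positive, so Lemma \ref{LY}(a) forces $\kappa\geq\eta T_*$. In the other direction, $M_\infty\geq M_{\ell_*}$, and Lemma \ref{LY}(b) applies with $a_4/a_2^2=g_*y_*^2R_*^d$. Letting $N\to\infty$, we get
\begin{align*}
\eta T_*\leq h/\bar M(h)\leq2T_*+R_*^dh^2\qquad\text{for all }h>0.
\end{align*}
Therefore
\begin{align}\label{high}
m^*(\beta)=0,\qquad\chi(\beta)\asymp1/T_* .
\end{align}

\para{The spontaneous magnetization.} Let $\beta>\beta_\infty$, so that $y_*=1+\eta$. Put $Q=Q_{\ell_*}$ and $B=T_*/\Gamma_*=b_*/g_*$. We apply Lemma \ref{LY}(b), and Lemma \ref{LY}(c) with $\zeta=3\eta$. The latter is allowed because $a_2a_6/a_4^2=\tilde a_6\leq K$. This gives
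\begin{align}\label{Qbounds}
5\eta B\leq Q(T_*)\leq Q\big((1+2\eta)T_*\big)\leq36\eta B,\qquad Q(2T_*)\geq B .
\end{align}
Since $\varphi^2Q(\varphi)$ is convex and nonnegative, the upper bound implies
\begin{align*}
Q(T_*+\kappa)\leq Q(T_*)+CB\,\kappa/T_*\qquad\text{for }0\leq\kappa\leq\eta T_* .
\end{align*}
Along a further subsequence, $Q(T_*)$ has a limit $q$. Let $N\to\infty$ in (\ref{sandwich}) at fixed $h>0$. With $\kappa=h/\bar M(h)$, we obtain
\begin{align*}
\bar M(h)^2\geq q-Cg_*B,\qquad\text{and}\qquad\bar M(h)^2\leq q+CB\,\kappa/T_*\quad\text{if }\kappa<\eta T_* .
\end{align*}
For small $g_1$, the first inequality gives $(M^*)^2\geq4\eta B>0$. Hence $\kappa\to0$ as $h\to0$, and the second inequality applies to small $h$. We conclude that
\begin{gather}
4\eta B\leq(M^*)^2\leq36\eta B,\label{low}\\
\bar M(h)^2-(M^*)^2\leq C\,(M^*)^2\,(g_*+\kappa/T_*)\qquad\text{if }\kappa<\eta T_* .\label{increment}
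\end{gather}

\para{The susceptibility in the ordered phase.} We keep $\beta>\beta_\infty$, and claim that
\begin{align}\label{lowchi}
\chi(\beta)\asymp1/T_* .
\end{align}
The term $g_*$ in (\ref{increment}) prevents us from letting $h\to0$ there. To reach smaller fields we use the models at scales $s\geq\ell_*$. Write $\tau=T(s)/T_*\in(0,1]$.

\emph{Step 1: a bound on the slope of $h_s$.} By (\ref{Qbounds}), (\ref{low}) and $\eta\leq1/400$, we have $(3M^*)^2<Q(2T_*)$ for large $N$. Hence $h_s(3M^*)\leq h_{\ell_*}(3M^*)\leq6T_*M^*$. Since $h_s$ is convex and nonnegative,
\begin{align}\label{slope}
h_s'(\mu)\leq6T_*\qquad\text{for }\mu\leq2M^*,\ s\in[\ell_*,\infty].
\end{align}
On $(M^*,2M^*]$, the function $f_\infty=h_\infty$ converges as $N\to\infty$ to the inverse $H$ of $\bar M$. This limit is convex and positive, with $H(M^*+)=0$. By (\ref{slope}), $H'(M^*+)\leq6T_*$. It remains to show that $H'(M^*+)\geq cT_*$.

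\emph{Step 2: approximation of $f_\infty$ by $f_s$.} Fix $\mu\in(M^*,2M^*]$. At the field $h_s=h_s(\mu)$, (\ref{slope}) gives $M_s/(h_sM_s')\leq12T_*M^*/h_s$. Also, $f_s''=|M_s''|/(M_s')^3$. So Lemma \ref{LY}(e) and (\ref{fflow}) yield
\begin{align}\label{fbounds}
0\leq\dot f_s\leq\frac{C\Vert j_s\Vert_\infty}{h_s}\Big(\frac{T_*M^*}{h_s}\Big)^{1/8},\qquad0\leq f_s''\leq\frac{CT_*^2}{h_s}\Big(\frac{T_*M^*}{h_s}\Big)^{1/8}.
\end{align}
We claim that, for large $N$ and all $s\geq\ell_*$,
\begin{align}\label{claim}
h_s\geq\tfrac12T(s)M^*,\qquad0\leq f_\infty-f_s\leq Cg_*T_*M^*\,\tau^{7/4}+o(1).
\end{align}
Here $o(1)$ refers to $N\to\infty$ at fixed $\mu$, uniformly in $s$.

To see this, note that $h_s\geq h_\infty\geq H(\mu)/2>0$ for large $N$. So the first inequality holds for large $s$. For the same reason, the part $CTN^{-d}$ of the bound on $\Vert j_s\Vert_\infty$ contributes $o(1)$ to the integral of $\dot f_s$. Let $s_0\geq\ell_*$ be minimal such that the first inequality holds on $[s_0,\infty)$. On this range, the remaining part $CTR^{-d}=CT^2b_*\tau^{(d-\alpha)/\alpha}$ contributes to $\dot f_s$ at most
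\begin{align*}
C\,T_*\frac{b_*}{M^*}\,\tau^{\frac78+\frac{d-\alpha}\alpha}\leq Cg_*T_*M^*\,\tau^{7/4},
\end{align*}
where we used (\ref{low}). Integration gives the second part of (\ref{claim}) on $[s_0,\infty)$.

Suppose that $s_0>\ell_*$. Then $h_{s_0}=\frac12T(s_0)M^*$, and so $T(s_0)M^*\geq H(\mu)$. But $f_\infty\geq0$ gives
\begin{align*}
h_{s_0}=f_{s_0}+T(s_0)\mu\geq(1-Cg_1)\,T(s_0)M^*-o(1),
\end{align*}
which is a contradiction for large $N$. This proves (\ref{claim}). Since $h_s$ is increasing, (\ref{fbounds}) now shows that
\begin{align}\label{curv}
f_s''\leq C\,(T_*/M^*)\,\tau^{-9/8}\qquad\text{on }[\mu,2M^*].
\end{align}

\emph{Step 3: summation over scales.} For $0<w\leq\frac12$, let $S(w)$ be the slope of the chord of $H$ between $(1+w)M^*$ and $(1+2w)M^*$. We replace $f_\infty$ by $f_s$ using (\ref{claim}), compare the chords of $f_s$ using (\ref{curv}), and let $N\to\infty$. Choosing $s$ so that $\tau=w^{2/3}$, we get
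\begin{align*}
S(w)-S(w/2)\leq CT_*\big(\tau^{7/4}/w+w\,\tau^{-9/8}\big)\leq CT_*\,w^{1/6}.
\end{align*}
Summing over $w,w/2,w/4,\dots$ gives $H'(M^*+)\geq S(w)-CT_*w^{1/6}$.

Now let $\mu=(1+w)M^*$ and $\kappa=H(\mu)/\mu$. By (\ref{increment}), either $\kappa\geq\eta T_*$ or $2w\leq C(g_1+\kappa/T_*)$. If $g_1\leq w/C$, both cases give $\kappa\geq cwT_*$. By convexity, $S(w)\geq H(\mu)/(wM^*)\geq cT_*$, with $c$ independent of $w$. We fix $w$ so small that $Cw^{1/6}\leq c/2$, and then take $g_1\leq w/C$. Both choices depend only on $d$ and $K$. This proves (\ref{lowchi}).

\para{Conclusion.} By (\ref{high}), (\ref{low}) and the monotonicity of $m^*$ in $\beta$, we have $\beta_\infty=\beta_c$. Since $c'\leq g_*\leq g_1$, the bounds (\ref{high}), (\ref{low}) and (\ref{lowchi}) say that
\begin{align*}
c'e^{-(d-\alpha)\ell_*/2}\leq m^*(\beta_c+t)\leq C'e^{-(d-\alpha)\ell_*/2},\qquad\chi(\beta_c\pm t)\asymp e^{\alpha\ell_*},
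\end{align*}
for $0<t\leq\eta/2$. In each case $\ell_*$ is related to $t$ by (\ref{tl}). Eliminating $\ell_*$ and using (\ref{exponents}) gives (\ref{mainm}) and (\ref{mainchi}). This proves Theorem \ref{main}.\qed

\appendix
\section{Estimates from the Lee--Yang theorem}

We prove Lemma \ref{LY}. Let $\varrho$ be the measure with mass $2/|\Lambda|$ at each $t_i$ of Theorem \ref{known}. Then
\begin{align*}
M(h)=\int\frac h{t^2+h^2}\ud\varrho(t)=h\,\Phi(h^2),\qquad\Phi(u)=\int\frac{\mathrm d\varrho(t)}{t^2+u}.
\end{align*}
The moments $\varrho_n=\int t^{-2n}\ud\varrho$ are $\varrho_1=a_2$, $\varrho_2=a_4/6$ and $\varrho_3=a_6/120$.

\medskip\noindent
(a), (b). The function $\Phi$ decreases strictly from $a_2$ to $0$. The Cauchy--Schwarz inequality gives $\Phi\Phi''\geq2(\Phi')^2$, so $1/\Phi$ is concave. For $\varphi\geq1/a_2$, the number $\varphi^2Q(\varphi)$ is the solution $u$ of $1/\Phi(u)=\varphi$. As the inverse of an increasing concave function it is convex, and it remains convex when extended by zero to $\varphi<1/a_2$. This proves (a). Part (b) says that $1/\Phi$ lies below its tangent at $u=0$.

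\medskip\noindent
(c). Let $u=\varphi^2Q(\varphi)$. By the Cauchy--Schwarz inequality,
\begin{align*}
\zeta a_2\geq a_2-\Phi(u)=u\int\frac{\mathrm d\varrho}{t^2(t^2+u)}\geq\frac{u\varrho_2^2}{\varrho_2+u\varrho_3}.
\end{align*}
The upper bound on $\zeta$ means that $\zeta a_2\varrho_3\leq\varrho_2^2/2$. Hence $u\leq2\zeta a_2/\varrho_2$, as claimed.

\medskip\noindent
(d). We have $M''\leq0$ by Theorem \ref{known}, and
\begin{align*}
M-hM'=\int\frac{2h^3}{(t^2+h^2)^2}\ud\varrho,\qquad-h^2M''=\int\frac{2h^3}{(t^2+h^2)^2}\cdot\frac{3t^2-h^2}{t^2+h^2}\ud\varrho .
\end{align*}
The last fraction is at most $3$.

\medskip\noindent
(e). Since $h/(t^2+h^2)=\mathrm{Re}\,(h+it)^{-1}$, we have $|M^{(n)}(h)|\leq n!\,h^{-n}M(h)$ for $n\geq1$. On $[h,2h]$, concavity therefore gives $0\leq M'\leq M'(h)$ and $|M^{(9)}|\leq Ch^{-9}M(h)$.

Every smooth function $\xi$ on $[0,1]$ satisfies $|\xi'(0)|\leq C(\sup|\xi|+\sup|\xi^{(8)}|)$. This follows from Taylor's formula and the equivalence of norms on polynomials of degree $7$. We apply it to $\xi(s)=M'(h+\theta hs)$, with $\theta=(hM'(h)/M(h))^{1/8}\leq1$, and find
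\begin{align*}
\theta h\,|M''(h)|\leq C\big(M'(h)+\theta^8M(h)/h\big)=2C\,M'(h).
\end{align*}
This is (e).\qed

\end{document}
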